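# Reciprocal lattice sums and the structure of Drinfeld modular forms of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the residue map identifies Drinfeld cusp forms with invariant harmonic cocycles, in every rank and for every coefficient ring and arithmetic group. We deduce the dimension formula and the freeness statement conjectured by Pink. For $\mathbb F_q[t]$ we prove that the modular forms of any principal level are generated by Eisenstein series of weight one, which answers a question of Gekeler.

## 1. Introduction

Let $F$ be a global function field of characteristic $p$ with constant field $\mathbb F_q$. Fix a place $\infty$, and let $A$ be the ring of functions regular away from it. Put $K=F_\infty$ and $C=\mathbb C_\infty$. Let $V=F^r$ with $r\ge2$.

A subgroup $\Gamma\subset \mathrm{GL}(V)$ is *arithmetic* if it is commensurable with $\mathrm{GL}_r(A)$. It is *$p'$-torsion free* if all its finite subgroups are $p$-groups. Fine congruence subgroups in Pink's sense have this property. We write $M_k(\Gamma)\supset S_k(\Gamma)$ for the modular forms and cusp forms of weight $k$ of Basson, Breuer and Pink [BBP].

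### Three problems and what was known

**The residue isomorphism.** For $r=2$, Teitelbaum [Te] identified cusp forms with harmonic cocycles on the Bruhat–Tits tree. For $r=3$, Gräf [Gr] constructed a residue map, and a right inverse under a non-criticality hypothesis which he verified for trivial coefficients. The map is conjectured to be an isomorphism, and the same is expected in all ranks [BGK, §1].

Böckle and Chinthalagiri Venkata [BC] resolved the Steinberg module by stable simplices for principal congruence subgroups. They leave the comparison with modular symbols and harmonic cocycles to future work.

**Dimensions.** Pink [P2, Introduction] conjectured that for fine congruence subgroups $\Gamma\subset\mathrm{SL}_r(A)$,
$$\dim S_k(\Gamma)=c(A,r)\,[\mathrm{SL}_r(A):\Gamma]\binom{k-1}{r-1}$$
with an unknown constant $c(A,r)$. He also conjectured that cusp forms are free over the group rings of quotients of such groups, and he asked for $\dim M_k(\Gamma)$. For $r\ge3$ the formula was known for $A=\mathbb F_q[t]$ and $t$-power level [PS, P1, P2].

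**Generators.** For $A=\mathbb F_q[t]$, Gekeler [Ge] asked whether the ring $\mathrm{Mod}(N)$ of modular forms for $\Gamma(N)$ equals the subring $\mathrm{Eis}(N)$ generated by Eisenstein series of weight one. He proved that the map between their projective spectra is bijective. Equality was known for $\deg N=1$ [P1, BBP]. For $N=t^n$, Pink [P2] showed that the cusp forms lie in $\mathrm{Eis}(N)$. For $r=2$, Cornelissen [Co] obtained generation after adding the cusp forms of weight two.

### Results

We settle all three problems. Let $\mathcal V_k$ be the dual of $\mathrm{Sym}^{k-r}V_C\otimes\bigwedge^rV_C$, which is zero for $k<r$. Let $\mathrm{Har}(\mathcal V_k)$ be the space of $\mathcal V_k$-valued harmonic cocycles on the Bruhat–Tits building. Let $\mathrm{St}$ be the Steinberg module of $\mathrm{GL}_r(F)$. Throughout, $k\ge1$.

**Theorem A.** *For every arithmetic $\Gamma$ there are natural isomorphisms*
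$$S_k(\Gamma)\xrightarrow{\ \mathrm{Res}\ }\mathrm{Har}(\mathcal V_k)^\Gamma\xleftarrow{\ \Theta\ }(\mathrm{St}\otimes\mathcal V_k)_\Gamma .$$
*The space $S_k(\Gamma)$ is spanned by the series $\sum_{\gamma\in\Gamma}\prod_{i=1}^r(\gamma y_i)^{-a_i}$. Here $y$ is a basis of $V$, viewed as a tuple of linear forms, and the $a_i\ge1$ have sum $k$.*

The residue map is $\mathrm{GL}_r(K)$-equivariant. So it commutes with Hecke operators, and taking eigenspaces in $S_k(\Gamma\cap\mathrm{SL}(V))$ gives the isomorphism for forms of every type.

**Theorem B.** *Let $\Gamma$ be arithmetic, and let $\zeta_A(s)=\sum_{\mathfrak a\neq0}\#(A/\mathfrak a)^{-s}$.*

1. *If $\Gamma$ is $p'$-torsion free, then*
$$\dim S_k(\Gamma)=\Bigl|\prod_{i=1}^{r-1}\zeta_A(-i)\Bigr|\,[\mathrm{SL}_r(A):\Gamma]\binom{k-1}{r-1},$$
*where the index is the generalized index of commensurable groups.*
2. *If $\Gamma$ is $p'$-torsion free and $\Gamma'\lhd\Gamma$ has finite index, then $S_k(\Gamma')$ is a free $C[\Gamma/\Gamma']$-module.*
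3. *We have $\dim M_k(\Gamma)=\sum_W\dim S_k(\Gamma_W)$. Here $W$ runs over the nonzero subspaces of $V$ modulo $\Gamma$, and $\Gamma_W$ is the image in $\mathrm{GL}(W)$ of the stabilizer of $W$.*

**Theorem C.** *Let $A=\mathbb F_q[t]$ and let $N\in A$ be nonconstant. Then $\mathrm{Mod}(N)=\mathrm{Eis}(N)$ in every rank. In particular, Gekeler's Eisenstein compactification is projectively normal and equals the Satake compactification.*

### Method

Our method has a parallel in work of Bassil and Papanikolas [BP]. Following Ferraro, they write dual special functions as reciprocal lattice sums $-\sum' a_i(t)/(a_1\pi_1+\dots+a_r\pi_r)$. They compute a pairing against specializations of these sums by residues, and read off its invertibility from the triangular shape of the answer.

We work with reciprocal sums over *frames* of lattice vectors. Their residues are sums of apartments, which gives the surjectivity in Theorem A. Sums over all frames differ from sums over primitive frames by an operator close to the identity, which gives Theorem C. Injectivity comes from a maximum principle, Proposition 7. No theorem of [BP] is needed in the proofs.

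## 2. Conventions and quoted results

Let $O\subset K$ be the valuation ring, $\pi$ a uniformizer and $\kappa$ the residue field. Normalize $|\pi|=1/\#\kappa$. Fix a finitely generated $A$-module $\Lambda\subset V$ of rank $r$. It is discrete and cocompact in $V_K$.

Let $\Omega=\Omega(V)$ be the space of injective $K$-linear maps $z:V_K\to C$. It is the cone over Drinfeld's period domain, and each $v\in V_K$ is a function on it. A *function of weight $k$* is a holomorphic $f$ with $f(cz)=c^{-k}f(z)$. Linear isomorphisms act by $(\gamma f)(z)=f(z\circ\gamma)$. For a tuple $y$ of vectors put $y^a=\prod y_i^{a_i}$. In rank one, all invariant functions of weight $k$ count as cusp forms.

From now on a *lattice* is an $O$-lattice $L\subset V_K$. Let $\|\cdot\|_L$ be the associated norm, and put
$$\Omega_L=\{z:\ |z(v)|=\|v\|_L\text{ for all }v\},\qquad |f|_L=\sup_{\Omega_L}|f|.$$
On polynomials, $|\cdot|_L$ is the Gauss norm in a basis of $L$.

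Let $\mathcal B$ be the Bruhat–Tits building. It is contractible, as is the fixed set of any finite subgroup. An arithmetic group has determinants in $\mathbb F_q^\times$. It therefore preserves volumes and vertex types, and its simplex stabilizers $\Gamma_\sigma$ are finite.

For an abelian group $R$, let $\mathrm{Har}(R)$ be the group of possibly infinite $(r-1)$-cycles of $\mathcal B$ with coefficients in $R$. We view these *harmonic cocycles* as functions on oriented chambers.

We use the following known facts.

**(Q1)** [SS, §1; BBP, §3] The period domain is smooth and connected. It is exhausted by affinoids on which every holomorphic function is a uniform limit of rational functions with poles along $K$-rational hyperplanes. In particular, $|f|_L>0$ if $f\ne0$.

**(Q2)** [BBP, §§4–6] Let $W\subset V$ be a hyperplane and $e\in V\setminus W$. Write $z=(z',x)$ with $z'=z|_{W_K}$ and $x=z(e)$. An invariant function of weight $k$ has an expansion $\sum_n f_n(z')u^n$ with holomorphic coefficients. For fixed $z'$, the parameter $u$ tends to $0$ exactly when $\mathrm{dist}(x,z'(W_K))\to\infty$. The function is modular if $f_n=0$ for all $n<0$ and all $W$. It is cuspidal if also $f_0=0$ for all $W$.

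**(Q3)** [BBP, Part II; P2] The spaces $M_k(\Gamma)$ are finite dimensional, and modular forms of weight zero are constant. For a cofinal set of ideals $N$, the ring of modular forms for $\Gamma(N)$ is integral over the algebra generated by the Eisenstein series $\sum_{v\in v_0+A^r}1/v$, where $v_0\in N^{-1}A^r\setminus A^r$.

**(Q4)** [Ha; S1, §3] The sum $\sum_{\sigma\in\Gamma\backslash\mathcal B}1/\#\Gamma_\sigma$ is finite. The number $\chi(\Gamma)=\sum_{\sigma\in\Gamma\backslash\mathcal B}(-1)^{\dim\sigma}/\#\Gamma_\sigma$ is multiplicative in the index, and $\chi(\mathrm{SL}_r(A))=\prod_{i=1}^{r-1}\zeta_A(-i)$.

**(Q5)** Let $\mathcal T$ be the poset of nonzero proper subspaces of $V$. By the Solomon–Tits theorem, its only nonzero reduced homology group is $\mathrm{St}=\tilde H_{r-2}(\mathcal T,\mathbb Z)$. This group is generated by the apartment classes $[y]$ of the bases $y$ of $V$. If $A$ is Euclidean, the $A$-bases of $\Lambda$ suffice [AR].

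## 3. Constant terms and reciprocal lattice sums

Put $\lambda(z)=\min_{0\ne v\in\Lambda}|z(v)|$. Call $f$ of weight $k$ *moderate* if $|f|\le B\lambda^{-k}$ for some constant $B$. This property does not depend on $\Lambda$.

Every hyperplane $W\subset V$ is the kernel of some nonzero $\eta\in\Lambda^*=\mathrm{Hom}_A(\Lambda,A)$. Put
$$d_\eta(z)=\inf\{|z(v)|:\ v\in V_K,\ \eta(v)=1\}.$$

**Lemma 1.** *A $\Gamma$-invariant function $f$ of weight $k$ is modular if and only if it is moderate. In that case its constant term $f_W$ at $W=\ker\eta$ lies in $M_k(\Gamma_W)$. Moreover, for $\epsilon\in|C^\times|$ with $\epsilon\le\lambda(z)$,*
$$|f(z)-f_W(z|_{W_K})|\le B\epsilon^{1-k}/d_\eta(z).\tag{1}$$

*Proof.* Eisenstein series are moderate, so by (Q3) the modular forms for a suitable $\Gamma(N)$ are moderate. For general $\Gamma$, apply this to the coefficients of $\prod(X-\gamma f)$, where $\gamma$ runs over $\Gamma(N)/(\Gamma\cap\Gamma(N))$.

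Conversely, let $f$ be moderate. Choose $e\in V$ with $\eta(e)=1$. Fix $z'\in\Omega(W)$ and $\epsilon\le\lambda(z')$, where $\lambda(z')$ refers to $\Lambda\cap W$. Put
$$g(x)=f(z',x),\qquad d(x)=\mathrm{dist}(x,z'(W_K))=d_\eta(z',x).$$
Nonzero elements of $A$ have absolute value at least $1$. Hence $d(x)\ge\epsilon$ implies $\lambda(z',x)\ge\epsilon$, and so $|g(x)|\le B':=B\epsilon^{-k}$.

For large $\rho\in|C^\times|$, the set $\{|x|\le\rho,\ d(x)\ge\epsilon\}$ is a disc with finitely many open discs $|x-s_j|<\epsilon$ removed, where $s_j\in z'(W_K)$. In the Mittag-Leffler decomposition $g=g_0+\sum g_j$, every term has norm at most $B'$ [FP, §2.2]. Thus
$$|g_j(x)|\le B'\epsilon/|x-s_j|,\qquad |g_0(x)-g_0(\tilde x)|\le B'|x-\tilde x|/\rho .$$
Letting $\rho\to\infty$ gives $|g(x)-g(\tilde x)|\le B'\epsilon/\min(d(x),d(\tilde x))$.

So $g$ has a limit, of absolute value at most $B'$, as $d(x)\to\infty$. By (Q2), $f$ is modular and the limit is $f_W(z')$. This proves (1) when $d_\eta(z)\ge\epsilon$. When $d_\eta(z)<\epsilon$, it holds because both terms on the left are at most $B'$.

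Taking $\epsilon=\lambda(z')$ shows that $f_W$ is moderate. Its description as a limit shows that it is $\Gamma_W$-invariant. Hence it is modular. ∎

For an arbitrary nonzero subspace $W$, define $f_W$ by taking constant terms along a flag from $V$ down to $W$.

This does not depend on the flag. By induction it suffices to treat $W=H_1\cap H_2$ for distinct hyperplanes $H_i$. Choose $e_i\in H_i\setminus W$ and fix $z'\in\Omega(W)$. Extend $z'$ to $z$ so that $|z(e_1)|$ and $|z(e_2)|$ tend to infinity in distinct cosets of $|K^\times|$, neither containing a value $|z'(w)|$. The decomposition $W_K\oplus Ke_1\oplus Ke_2$ is then orthogonal for $|z(\cdot)|$. Applying (1) to $f$ and to $f_{H_i}$ gives $f(z)\to(f_{H_i})_W(z')$ for both $i$.

**Lemma 2.** *Let $f\in S_k(\Gamma)$, let $L_0$ be a lattice, and let $\delta>0$. Then $|f|_L<\delta$ for all but finitely many $L\subset L_0$.*

*Proof.* Put $\epsilon=\min_{0\ne v\in\Lambda}\|v\|_{L_0}$. Then $\lambda\ge\epsilon$ on every $\Omega_L$ with $L\subset L_0$.

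Fix $n$, and let $L^*$ denote the dual lattice. For all but finitely many $L\subset L_0$, the volume of $\pi^nL^*$ exceeds the covolume of $\Lambda^*$. So $\pi^nL^*$ contains a nonzero $\eta\in\Lambda^*$. Then $d_\eta\ge|\pi|^{-n}$ on $\Omega_L$, and (1) gives $|f|_L\le B\epsilon^{1-k}|\pi|^n$. ∎

An *$s$-frame* is a linearly independent $s$-tuple in $V$.

**Lemma 3.** *Let $\mathcal Y$ be a $\Gamma$-stable set of $s$-frames whose entries lie in a finitely generated $A$-module. Let $a_1,\dots,a_s\ge1$ have sum $k$. Then*
$$Z(\mathcal Y,a)=\sum_{y\in\mathcal Y}y^{-a}$$
*lies in $M_k(\Gamma)$, and $Z(\mathcal Y,a)_W=Z(\mathcal Y\cap W^s,a)$ for every nonzero subspace $W$.*

*Proof.* The terms tend to zero uniformly on each set $\{z:|z(v)|\ge\|v\|_L\text{ for all }v\}$. Every affinoid of $\Omega$ lies in such a set, so the sum is holomorphic. It is visibly invariant and moderate.

Let $W$ be a hyperplane. Fix $z'$ and let $x=z(e)$ tend to infinity with $|x|\notin|z'(W_K)|$. Then $z$ stays in one of the sets above, so we may take the limit term by term. A term tends to zero unless $y\in W^s$, in which case it is constant. Iterating gives the general case. ∎

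In particular $Z(\Gamma y,a)\in S_k(\Gamma)$ for every basis $y$ of $V$. Related rank two series, following Kurihara, are studied in [BGP], where a higher rank construction is announced.

## 4. Residues and a maximum principle

For a $K$-basis $x$ of $V_K$, let $\sigma_x$ be the chamber with ordered vertices
$$\langle\pi x_1,\dots,\pi x_i,x_{i+1},\dots,x_r\rangle_O\qquad(0\le i<r).$$
Let $[\mathcal A_x]\in\mathrm{Har}(\mathbb Z)$ be the fundamental cycle of the apartment $\mathcal A_x$, normalized to have value $1$ on $\sigma_x$. Scaling the $x_i$ leaves this cycle unchanged. Permuting them multiplies it by the sign.

Put $U_x=\{|x_1|>\dots>|x_r|>|\pi x_1|\}$. On $U_x$, a nonzero vector $\sum c_ix_i\in V_K$ has the strictly dominant term $c_jx_j$, where $j$ is the first index with $|c_j|$ maximal. In particular $U_x\subset\Omega$.

Write $d\log x=\bigwedge_i dx_i/x_i$. As in [ST, Gr], define $\mathrm{res}_x(g\,d\log x)$ to be the constant coefficient of the Laurent series of $g$ on $U_x$. By Cauchy's estimate, this functional is continuous for uniform convergence on affinoids.

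**Lemma 4.** *For $K$-bases $x,y$ and $b\in\mathbb Z^r$, the residue $\mathrm{res}_x(y^b\,d\log y)$ is $[\mathcal A_y](\sigma_x)$ if $b=0$, and is zero otherwise.*

*Proof.* After scaling, write $y_i=x_{w(i)}(1+\varepsilon_i)$, where $x_{w(i)}$ is the dominant term. Replace the coefficients of the Laurent polynomials $\varepsilon_i$ by indeterminates $\mathbf T$. The residue is then the specialization of an element of $\mathbb Z[[\mathbf T]]$, which we may compute over $\mathbb Q$.

Exact forms have residue zero. Over $\mathbb Q$, the form $y^b\,d\log y$ is exact for $b\ne0$, and each $d\log(1+\varepsilon_i)$ is exact. So the residue vanishes for $b\neq0$. For $b=0$ it equals the residue of $\bigwedge_i dx_{w(i)}/x_{w(i)}$.

This is $\mathrm{sgn}(w)$ if $w$ is a permutation, and zero otherwise. Finally, $w$ is a permutation exactly when $y$ is an orthogonal basis for the norms in the interior of $\sigma_x$, that is, when $\sigma_x\subset\mathcal A_y$. ∎

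Every rational function with poles along $K$-rational hyperplanes is a linear combination of monomials $y^b$ in $K$-bases $y$. This is the usual partial fraction decomposition (cf. [BV]): a dependence $v_0=\sum c_jv_j$ among denominators is removed by repeatedly multiplying by $1=\sum c_jv_j/v_0$.

Identify $\mathrm{Sym}^{k-r}V_C\otimes\bigwedge^rV_C$ with the space of polynomial $r$-forms $\omega$ that are homogeneous of degree $k$. For $f$ of weight $k$, put
$$(\mathrm{Res}f)(\sigma_x)(\omega)=\mathrm{res}_x(f\omega).$$
For rational $f$ as above, Lemma 4 shows that this is a well-defined element of $\mathrm{Har}(\mathcal V_k)$. The same follows for all $f$ by (Q1), since each relation to be checked involves finitely many residues. The map Res is $\mathrm{GL}(V_K)$-equivariant by construction.

For any basis $y$, the forms $y^a\,d\log y$ with $a_i\ge1$ and $\sum a_i=k$ are a basis of these polynomial forms. Let $\delta_{y,a}$ be the dual basis of $\mathcal V_k$. Then $\dim\mathcal V_k=\binom{k-1}{r-1}$, and Lemma 4 gives
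$$\mathrm{Res}(y^{-a})=[\mathcal A_y]\otimes\delta_{y,a}.\tag{2}$$

**Lemma 5.** *Let $E$ be a $\kappa$-vector space of dimension $n\ge1$. Let $h\ne0$ lie in $\mathrm{Sym}(E_{\bar\kappa})[1/v:0\ne v\in E]$. Suppose that $\deg_{x_1}h<0$ for every basis $x$ of $E$. Then, for some basis $x$ and some $a_1,\dots,a_n\ge1$, the monomial $x^{-a}$ occurs in the expansion of $h$ in $\bar\kappa((x_1))\cdots((x_n))$.*

*Proof.* The function $h$ is not a polynomial. So it has a pole of some order $m\ge1$ along $v=0$ for some $v\in E$. Write $v^mh=Q/\prod w_j$ with $w_j\in E\setminus\kappa v$, and let $g\neq0$ be its restriction to $v=0$. If $n=1$ we are done.

Otherwise consider any basis $x_1,\dots,x_{n-1},v$ of $E$. Setting $v=0$ does not increase $\deg_{x_1}Q$ and does not change $\deg_{x_1}w_j$. Hence $g$ satisfies the hypothesis on $E/\kappa v$. Apply induction to $g$, lift the resulting basis, and take $x_n=v$ and $a_n=m$. ∎

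For $c\in\mathrm{Har}(\mathcal V_k)$, let $|c|_L$ be the supremum of $|c(\sigma)(\omega)|$ over chambers $\sigma$ with vertex $L$ and over $\omega\in\mathrm{Sym}_O^{k-r}L\otimes\bigwedge^rL$. For $k<r$ it is zero.

**Lemma 6.** *Let $f$ have weight $k$. If $|f|_{L'}<|f|_L$ for every maximal sublattice $L'\subset L$, then $|f|_L\le|\mathrm{Res}f|_L$.*

*Proof.* Normalize $|f|_L=1$. Fix finitely many bases $x$ of $L$ that lift all bases of $L/\pi L$. It suffices to find one of them, and $a_i\ge1$ with sum $k$, such that the coefficient of $x^{-a}$ in $f$ on $U_x$ has absolute value $1$.

The hypothesis and this assertion involve finitely many norms and coefficients. So by (Q1) we may assume $f=Q/\prod v_j$, where $v_j\in L\setminus\pi L$ and $Q$ is homogeneous of Gauss norm $1$. The reduction $\bar f=\bar Q/\prod\bar v_j$ is nonzero and homogeneous of degree $-k$.

Let $x$ be a basis of $L$ and put $L'=\langle\pi x_1,x_2,\dots,x_r\rangle$. Then
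$$|v_j|_{L'}=|\pi|^{-\deg_{x_1}\bar v_j},\qquad |Q|_{L'}\ge|\pi|^{-\deg_{x_1}\bar Q}.$$
Thus $1>|f|_{L'}\ge|\pi|^{-\deg_{x_1}\bar f}$, so $\deg_{x_1}\bar f<0$. Lemma 5 now supplies $x$ and $a$ for $\bar f$, and homogeneity forces $\sum a_i=k$.

It remains to compare the two expansions. On $U_x$, each $v_j$ is a unit of $O$ times $x_i(1+\varepsilon)$ for some $i$. Here $\varepsilon$ is a polynomial over $O$, without constant term, in
$$x_2/x_1,\ \dots,\ x_r/x_{r-1},\ \pi x_1/x_r .$$
Expanding geometric series shows that the Laurent coefficients of $f$ are integral and reduce to those of $\bar f$ in $\bar\kappa((x_1))\cdots((x_r))$. So the coefficient of $x^{-a}$ is a unit. ∎

**Proposition 7.** *For $f\in S_k(\Gamma)$ and every lattice $L_0$,*
$$|f|_{L_0}\le\sup_{L\subset L_0}|\mathrm{Res}f|_L.$$
*In particular, $\mathrm{Res}$ is injective on $S_k(\Gamma)$.*

*Proof.* Assume $f\ne0$. By Lemma 2, the maximum of $|f|_L$ over $L\subset L_0$ is attained, and only by finitely many lattices. Apply Lemma 6 to one that is minimal under inclusion. ∎

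## 5. Harmonic cocycles and the Steinberg module

Following Serre [S2, II.2.9], call a simplex *$\Gamma$-stable* if its stabilizer in $\Gamma$ is trivial. For nonconstant $b\in A$, let $\Gamma(b)$ be the kernel of $\mathrm{GL}(\Lambda)\to\mathrm{GL}(\Lambda/b\Lambda)$. It is $p'$-torsion free.

**Lemma 8.** *If $|b|$ is large enough, a harmonic cocycle with any coefficients that vanishes on all $\Gamma(b)$-stable chambers is zero.*

*Proof.* Choose $n\ge0$ with $A+\pi^{-n}O=K$, and let $|b|\ge|\pi|^{-n-2}$. Let $c\ne0$ be harmonic. Let $\Sigma$ be the set of lattices whose class is a vertex of a chamber in the support of $c$.

*Claim: for $L\in\Sigma$ and a line $\ell\subset L/\pi L$, some maximal sublattice $L'\in\Sigma$ of $L$ satisfies $\ell\not\subset L'/\pi L$.*

Chambers at $L$ correspond to full flags $E_1\subset\dots\subset E_r=L/\pi L$. Choose one in the support for which the least index $j$ with $\ell\subset E_j$ is as large as possible. Suppose $j<r$. The cycle condition gives another flag in the support that differs only at $E_j$. Since $E_j=E_{j-1}+\ell$, the new flag has a larger index, a contradiction. So $j=r$, and the preimage of $E_{r-1}$ proves the claim.

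All sufficiently large lattices satisfy $\Lambda+L=V_K$, and this condition bounds the volume of $L$ from below. Choose $L\in\Sigma$ of least volume satisfying it.

Suppose $0\ne v\in\Lambda\cap\pi^{n+1}L$. Then $Kv=Av+\pi^{-n}Ov\subset\Lambda+\pi L$. Apply the claim to the reduction of $Kv\cap L$. This gives $L'\in\Sigma$ with $L=L'+(Kv\cap L)\subset L'+\Lambda$, contradicting minimality. Hence $\Lambda\cap\pi^{n+1}L=0$.

If $\gamma\in\Gamma(b)$ fixes $L$, then $(\gamma-1)/b$ maps $\Lambda\cap\pi^{-1}L$ into $\Lambda\cap\pi^{n+1}L=0$. But $\Lambda\cap\pi^{-1}L$ surjects onto $\pi^{-1}L/L$, so it spans $V_K$. Thus $\gamma=1$. Every chamber at $L$ is therefore stable, and one of them lies in the support of $c$. ∎

Let $\Gamma$ be $p'$-torsion free. The simplices that are not stable form a subcomplex $X$. Put $D_i=C_i(\mathcal B,X;\mathbb Z)$. These are free $\mathbb Z[\Gamma]$-modules, of finite rank by (Q4).

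For principal congruence subgroups, the exact sequence in the next lemma is due to [BC], which adapts work of Quillen and Grayson. Our proof uses the method of [Qu].

**Lemma 9.** *There is a split exact sequence of $\mathbb Z[\Gamma]$-modules*
$$0\to\mathrm{St}\to D_{r-1}\to\dots\to D_0\to0\tag{3}$$
*in which $[y]$ maps to the restriction of $[\mathcal A_y]$ to the stable chambers.*

*Proof.* Let $\mathcal U$ be the poset of nontrivial unipotent subgroups of $\Gamma$. By Kolchin's theorem they are unitriangular in some basis, so they are locally finite and have nonzero fixed vectors. Let $\mathcal U_0\subset\mathcal U$ consist of the finite ones. These are all the nontrivial finite subgroups of $\Gamma$.

We apply Quillen's fibre lemma [Qu, Prop. 1.6] to three maps.

* The map $X\to\mathcal U_0$, $\sigma\mapsto\Gamma_\sigma$. Its fibres $\{\sigma:\Gamma_\sigma\supset H\}=\mathcal B^H$ are contractible.
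* The inclusion $\mathcal U_0\to\mathcal U$. Its fibres $\{H'\in\mathcal U_0:H'\subset H\}$ are nonempty and directed, hence contractible.
* The map $\mathcal U\to\mathcal T$, $H\mapsto V^H$. Let $U\ne1$ be the subgroup of $\Gamma$ acting trivially on $W$ and on $V/W$. The fibre $\{H:V^H\supset W\}$ is contracted by $H\subset HU\supset U$.

So $w:\sigma\mapsto V^{\Gamma_\sigma}$ is a homotopy equivalence $X\to\mathcal T$, and it commutes with $\Gamma$. Since $H_i(\mathcal B,X)=\tilde H_{i-1}(X)$, (Q5) gives (3). The sequence splits because the $D_i$ are free.

Now let $y$ be a basis of $V$. Identify $\mathcal A_y$ with $\{\xi\in\mathbb R^r:\sum\xi_i=0\}$, where $y_i$ has norm $|\pi|^{-\xi_i}$ at $\xi$. Consider the nonzero $c\in F$ for which the elementary map $y_i\mapsto y_i+cy_j$ lies in $\Gamma$. Let $|\pi|^{-m_{ij}}$ be their least absolute value. Put
$$I(\xi)=\{i:\ \xi_i-\xi_j<m_{ij}\text{ for all }j\ne i\}.$$
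This set is constant on open simplices, and $I(\sigma)\subset I(\tau)$ if $\sigma$ is a face of $\tau$.

If $i\notin I(\sigma)$, then $\Gamma_\sigma$ contains a nontrivial elementary map moving $y_i$. Therefore
$$V^{\Gamma_\sigma}\subset w'(\sigma):=\langle y_i:i\in I(\sigma)\rangle .$$
As $\xi\to\infty$ we have $\min_j\xi_j\to-\infty$. So outside a large ball, $\xi_i<0$ for all $i\in I(\xi)$. There $I(\xi)$ is a proper subset, all simplices lie in $X$, and the maps $w\le w'$ to $\mathcal T$ are homotopic.

Realize the spherical apartment of $y$ as the boundary of the simplex in $\mathcal A_y$ with vertices $p_i$, where $\langle p_i,\xi\rangle=-\xi_i$. Outside the ball, the realization of $w'$ sends $\xi$ into the convex hull of the $p_i$ with $i\in I(\xi)$. Hence $\langle w'(\xi),\xi\rangle>0$, so $w'$ is homotopic to the inclusion in $\mathcal A_y\setminus\{0\}$.

Thus $w$ sends the boundary of a large finite piece of $[\mathcal A_y]$ to the fundamental class $[y]$. This also fixes our sign convention for $[y]$. ∎

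By Lemmas 8 and 9, applied to $\Gamma(b)$, the rule $[y]\mapsto[\mathcal A_y]$ defines a homomorphism $\mathrm{St}\to\mathrm{Har}(\mathbb Z)$. For any arithmetic $\Gamma$ and any $C[\Gamma]$-module $R$, define
$$\Theta_\Gamma:(\mathrm{St}\otimes R)_\Gamma\to\mathrm{Har}(R)^\Gamma,\qquad [y]\otimes m\mapsto\sum_{\gamma\in\Gamma}[\mathcal A_{\gamma y}]\otimes\gamma m .$$

The sum is locally finite. Indeed, if $L$ is a vertex of $\mathcal A_{\gamma y}$, then $\prod_i\|\gamma y_i\|_L$ equals the norm of $y_1\wedge\dots\wedge y_r$. The vectors $\gamma y_i$ lie in a fixed discrete $A$-module, so only finitely many $\gamma$ are possible.

**Proposition 10.** *The map $\Theta_\Gamma$ is an isomorphism.*

*Proof.* First let $\Gamma\subset\Gamma(b)$, with $b$ as in Lemma 8. Summation over $\Gamma$ identifies $(D_i\otimes R)_\Gamma$ with the invariant, possibly infinite, $R$-valued chains on stable $i$-simplices. Every chamber containing a stable face is stable. So restriction to stable chambers gives a map
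$$\mathrm{Har}(R)^\Gamma\to\ker\bigl((D_{r-1}\otimes R)_\Gamma\to(D_{r-2}\otimes R)_\Gamma\bigr)=(\mathrm{St}\otimes R)_\Gamma .$$
It is injective by Lemma 8, and it is a left inverse of $\Theta_\Gamma$ by Lemma 9. So both maps are isomorphisms.

In general, choose $\Gamma'\lhd\Gamma$ of finite index inside $\Gamma(b)$. Put $G=\Gamma/\Gamma'$ and $Y=(\mathrm{St}\otimes R)_{\Gamma'}$. The preimage in $\Gamma$ of a Sylow $p$-subgroup $P\subset G$ is $p'$-torsion free. Sequence (3) for that preimage shows that $Y$ is projective over $C[P]$, hence over $C[G]$. So the norm map $Y_G\to Y^G$ is bijective. Its composite with $\Theta_{\Gamma'}$ is $\Theta_\Gamma$. ∎

## 6. Proofs of Theorems A and B

**Proof of Theorem A.** By Lemma 3 and (2), $Z(\Gamma y,a)$ is a cusp form with
$$\mathrm{Res}\,Z(\Gamma y,a)=\Theta_\Gamma([y]\otimes\delta_{y,a}).\tag{4}$$
These residues span $\mathrm{Har}(\mathcal V_k)^\Gamma$ by Proposition 10 and (Q5). The map Res is injective by Proposition 7. ∎

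**Proof of Theorem B, parts 1 and 2.** Put $n(\Gamma)=\sum_i(-1)^{r-1-i}\,\mathrm{rank}_{\mathbb Z[\Gamma]}D_i$. Apply $(-\otimes\mathcal V_k)_{\Gamma'}$ to the split sequence (3). By Theorem A, $S_k(\Gamma')$ is stably free over $C[\Gamma/\Gamma']$. By the Krull–Schmidt theorem it is free, of rank $n(\Gamma)\binom{k-1}{r-1}$. This proves part 2. It also gives
$$\dim S_k(\Gamma)=n(\Gamma)\binom{k-1}{r-1},\qquad n(\Gamma')=[\Gamma:\Gamma']\,n(\Gamma).$$

The $\Gamma$-orbit of a $\Gamma'$-stable simplex $\sigma$ splits into $[\Gamma:\Gamma']/\#\Gamma_\sigma$ orbits of $\Gamma'$. Hence
$$n(\Gamma)=\sum_{\substack{\sigma\in\Gamma\backslash\mathcal B\\ \Gamma_\sigma\cap\Gamma'=1}}\frac{(-1)^{r-1-\dim\sigma}}{\#\Gamma_\sigma}.$$
Let $\Gamma'$ run through a decreasing sequence with trivial intersection. Absolute convergence gives $n(\Gamma)=(-1)^{r-1}\chi(\Gamma)$. Part 1 follows from (Q4). ∎

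**Proof of Theorem B, part 3.** Let $M^{(s)}\subset M_k(\Gamma)$ consist of the $f$ with $f_W=0$ whenever $0<\dim W<s$. Thus $M^{(1)}=M_k(\Gamma)$ and $M^{(r+1)}=0$.

Let $\mathcal S_s$ be the space of families $(g_W)_{\dim W=s}$ with $g_W\in S_k(\Gamma_W)$ and $g_{\gamma W}=\gamma g_W$ for $\gamma\in\Gamma$. It is the direct sum of the $S_k(\Gamma_W)$ over the finitely many orbits of such $W$. Taking constant terms gives a map
$$\rho_s:M^{(s)}\to\mathcal S_s$$
with kernel $M^{(s+1)}$.

Let $y$ be a basis of an $s$-dimensional subspace $W$. By Lemma 3, $Z(\Gamma y,a)$ lies in $M^{(s)}$. Its image is supported on the orbit of $W$, and its component at $W$ is $Z(\Gamma_Wy,a)$. These components span $S_k(\Gamma_W)$, by Theorem A if $s\ge2$ and trivially if $s=1$. So $\rho_s$ is surjective. ∎

We need one more consequence.

**Lemma 11.** *If $f\in S_k(\Gamma)$, then $|f|_L\,\mathrm{vol}(L)^{-k/r}$ is bounded over all lattices $L$.*

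*Proof.* We may assume $\Gamma$ is $p'$-torsion free. Put $c=\mathrm{Res}f$. Since $c$ is in the image of $\Theta_\Gamma$, each value has the form $c(\sigma)=\sum_{h\in\Gamma_\sigma}hm$ with $m\in\mathcal V_k$.

The norm element spans the socle of the group algebra of a finite $p$-group. So if $c(\sigma)\ne0$, then $m$ generates a free $C[\Gamma_\sigma]$-module, and $\#\Gamma_\sigma\le\dim\mathcal V_k$. By (Q4), $c$ has finite support modulo $\Gamma$.

The quantity $|c|_L\,\mathrm{vol}(L)^{-k/r}$ is invariant under $\Gamma$ and under homotheties, so it is bounded. Now apply Proposition 7. ∎

The lemma holds trivially in rank one.

## 7. Proof of Theorem C

Let $A=\mathbb F_q[t]$, $\Lambda=A^r$ and $\Gamma=\Gamma(N)$. All congruences are modulo $N\Lambda$. For $v\in\Lambda\setminus N\Lambda$ put $E_{m,v}=\sum_{v'\equiv v}v'^{-m}$. The ring $\mathrm{Eis}(N)$ is generated by the $E_{1,v}$.

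**Step 1: every $E_{m,v}$ lies in $\mathrm{Eis}(N)$.** This is Goss's standard argument. Let $\exp$ be the exponential function of $z(N\Lambda)$. Then $E_{1,v}=1/\exp(z(v))$, and
$$\exp(Nx)=N\exp(x)\prod_{0\ne v\in\Lambda/N\Lambda}\bigl(1-E_{1,v}\exp(x)\bigr).$$
Comparing coefficients shows inductively that the coefficients of $\exp$ lie in $\mathrm{Eis}(N)$. The assertion follows from
$$\sum_{m\ge1}E_{m,v}\,x^{m-1}=\frac{E_{1,v}}{1-E_{1,v}\exp(x)}.$$

**Step 2: sums over primitive frames.** Call a frame *primitive* if it is a basis of a direct summand of $\Lambda$. Two congruent primitive $s$-frames lie in one $\Gamma$-orbit.

For $s=r$ this is immediate. For $s<r$ we may take the frames to be $e=(e_1,\dots,e_s)$ and $ge$, with $g\in\mathrm{SL}_r(A)$. Modulo $N$, the matrix $g$ has the form $\left(\begin{smallmatrix}1&*\\0&h\end{smallmatrix}\right)$ with $h\in\mathrm{SL}_{r-s}(A/N)$. Lift this to $g'\in\mathrm{SL}_r(A)$ of the same form. Then $gg'^{-1}\in\Gamma$ sends $e$ to $ge$.

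By (4), the last assertion of (Q5), and the proof of Theorem B(3), the space $\mathcal S_s$ is spanned by the families
$$P(y,a)=\rho_sZ(\Gamma y,a),\qquad y\text{ a primitive $s$-frame}.$$
By the orbit statement, $P(y,a)_W$ is the sum of $y'^{-a}$ over all bases $y'\equiv y$ of $\Lambda\cap W$.

**Step 3: sums over all frames.** For primitive $y$ put
$$E(y,a)=\prod_{i=1}^sE_{a_i,y_i}=\sum_{y'\in\Lambda^s,\ y'\equiv y}y'^{-a}.$$
This lies in $\mathrm{Eis}(N)$ by Step 1. Each $y'$ is linearly independent, because it is so modulo a prime dividing $N$. Hence $E(y,a)\in M^{(s)}$ by Lemma 3.

We will show that the families $\rho_sE(y,a)$ span $\mathcal S_s$. Descending induction on $s$ then gives $M_k(\Gamma)\subset\mathrm{Eis}(N)$.

**Step 4: the comparison operator.** For $\dim W=s$, let $\mathrm{vol}_W$ be the Haar measure on $W_K$ for which $\Lambda\cap W$ has covolume $1$. By Lemma 11 and (Q1),
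$$\|g\|=\sup_W\ \sup_{L\subset W_K}|g_W|_L\,\mathrm{vol}_W(L)^{-k/s}$$
is a norm on $\mathcal S_s$. The formula also makes sense for arbitrary families of functions on the sets $\Omega_L$.

Call a finite-index submodule $\Lambda'\subset\Lambda\cap W$ *admissible* if there is an isomorphism $\iota$ from $\Lambda'$ onto a direct summand of $\Lambda$ with $\iota(v)\equiv v$ for all $v\in\Lambda'$. Fix such an $\iota$ for each admissible $\Lambda'$, taking the identity for $\Lambda'=\Lambda\cap W$. Define
$$(\Phi g)_W=\sum_{\Lambda'\text{ admissible}}\iota^{-1}(g_{\iota W}).$$

We have $\mathrm{vol}_{\iota W}(\iota L)=\mathrm{vol}_W(L)/[\Lambda\cap W:\Lambda']$. Hence
$$|\iota^{-1}(g_{\iota W})|_L=|g_{\iota W}|_{\iota L}\le\|g\|\,\mathrm{vol}_W(L)^{k/s}\,[\Lambda\cap W:\Lambda']^{-k/s}.$$
There are finitely many submodules of each index. So the sum converges on every $\Omega_L$, and
$$\|\Phi g-g\|\le q^{-k/s}\|g\|.\tag{5}$$

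Take $g=P(y,a)$. By Step 2, the term indexed by $\Lambda'$ is the sum of $y'^{-a}$ over the bases $y'\equiv y$ of $\Lambda'$. Conversely, each frame $y'\equiv y$ in $\Lambda\cap W$ spans an admissible module, as the map $y'\mapsto y$ shows. Therefore
$$\Phi P(y,a)=\rho_sE(y,a).$$

Since the $P(y,a)$ span $\mathcal S_s$, the linear map $\Phi$ sends $\mathcal S_s$ to itself. It is injective by (5), and hence bijective because $\mathcal S_s$ has finite dimension. So the $\rho_sE(y,a)$ span $\mathcal S_s$, and $\mathrm{Mod}(N)=\mathrm{Eis}(N)$.

The ring $\mathrm{Mod}(N)$ is normal, and its projective spectrum is the Satake compactification [Ge, P2]. This gives the last assertion of the theorem. ∎

**Corollary 12.** *For $A=\mathbb F_q[t]$, nonconstant $N$ and $k\ge1$,*
$$\dim M_k(\Gamma(N))=\sum_{s=1}^r\frac{u_s}{(q-1)(q^2-1)\cdots(q^s-1)}\binom{k-1}{s-1},$$
*where $u_r=(q-1)\,\#\mathrm{SL}_r(A/N)$ and, for $s<r$,*
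$$u_s=|N|^{rs}\prod_{\mathfrak p\mid N}\prod_{i=0}^{s-1}\bigl(1-|\mathfrak p|^{i-r}\bigr).$$

*Proof.* By Step 2, $u_s$ is the number of $\Gamma(N)$-orbits of primitive $s$-frames. This number is also $\sum_W[\mathrm{GL}(\Lambda\cap W):\Gamma_W]$, summed over orbits of $s$-dimensional subspaces. Each $\Gamma_W$ is $p'$-torsion free, and $\zeta_A(-i)=1/(1-q^{i+1})$. Now apply Theorem B. ∎
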